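\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{algo}[theorem]{Algorithm}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\Exp}{\mathbb E}
\DeclareMathOperator{\Pp}{\mathbb P}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\title{Optimal Separated Sets and the Fastest Mixing Time of Vertex Expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how far apart two linear-sized subsets of $n$ well-spread unit vectors can always be placed, and how fast a vertex expander can always be made to mix.
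\begin{itemize}
\item There are always two linear-sized subsets at squared distance $\Omega(\log\log n/\log n)$. This is optimal, even when each vector is orthogonal to all but $n^{\gamma}$ of the others, for any fixed $\gamma>0$.
\item Every vertex expander supports a symmetric Markov chain with mixing time $O(\log^2 n/\log\log n)$, and on some vertex expanders no symmetric chain does better.
\end{itemize}
The first statement gives the exact answer to the question behind Steurer's conjecture on separated sets. For vectors that also satisfy the squared triangle inequality, our examples have separation $O(\sqrt{\log\log n/\log n})$. So the structure theorem of Arora, Rao and Vazirani is tight up to a factor $\sqrt{\log\log n}$ for nearly orthogonal vectors. The best previous examples, due to Ebrahimnejad and Oveis Gharan, had separation $(\log n)^{-1/4+o(1)}$ and $L_2$-mixing time $(\log n)^{5/4-o(1)}$.

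The positive results come from running a chaining argument at a scale where volume grows slowly. The examples are nets in arithmetic quotients of a product of hyperbolic planes.
\end{abstract}

\section{Introduction}

Most general methods for partitioning a graph lose a logarithmic factor, and it is a recurring question when this loss can be avoided. Alev, Anari, Lau and Oveis Gharan~\cite{AALO} showed that it disappears if the clusters only need to have the effective resistances of an expander. In this paper we study two related settings in which the size of the loss was unknown: rounding vector solutions, and reweighting a graph to speed up its random walk. Definitions are collected in Section~\ref{sec:prelim}.

\paragraph{Separated Sets:}
Let $v_1,\dots,v_n$ be unit vectors whose average squared distance is $\Omega(1)$. Two sets $A,B\subseteq[n]$ are $\Delta$-separated if $\|v_i-v_j\|^2\ge\Delta$ for all $i\in A$ and $j\in B$. We want such sets of size $\Omega(n)$ with $\Delta$ as large as possible. Two bounds are classical.
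\begin{itemize}
\item A random projection gives $\Delta=\Omega(1/\log n)$.
\item If the squared distances satisfy the triangle inequality, then $\Delta=\Omega(1/\sqrt{\log n})$. This is the structure theorem of Arora, Rao and Vazirani~\cite{ARV}, which underlies their algorithm for sparsest cut.
\end{itemize}

\paragraph{Fastest Mixing:}
Given a graph $G$, we may choose any symmetric Markov chain supported on its edges~\cite{BDX,Roch}. Let $\lambda^*(G)$ be the largest spectral gap and $\tau^*(G)$ the smallest mixing time of such a chain. Olesker-Taylor and Zanetti~\cite{OZ} related the former to the vertex expansion $\psi(G)$ by the Cheeger inequality
\[
\frac{\psi(G)^2}{\log n}\lesssim\lambda^*(G)\lesssim\psi(G).
\]
Thus $\tau^*(G)=O(\log^2n)$ for every vertex expander. Kwok, Lau and Tung~\cite{KLT} and Jain, Pham and Vuong~\cite{JPV} replaced $\log n$ in the inequality by the logarithm of the maximum degree. Graphs on the sphere show that this dependence on the degree is necessary~\cite{KLT}.

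\paragraph{Motivations:}
In subexponential time, conditioning a semidefinite hierarchy makes the average correlation $\Exp_{i,j}|\langle v_i,v_j\rangle|$ polynomially small~\cite{BRS}. Steurer~\cite{Steurer} conjectured that any unit vectors with this property contain linear-sized $\Omega(1)$-separated sets. He showed that this would give a constant factor approximation for sparsest cut in subexponential time. In the language of random walks, the conjecture says that vertex expanders can be reweighted to mix in $O(\log n)$ steps; see~\cite{EO}.

Ebrahimnejad and Oveis Gharan~\cite{EO} recently refuted it using high dimensional expanders. Their vectors have average correlation $n^{-1+o(1)}$, satisfy the triangle inequality, and have separation at most $(\log n)^{-1/4+o(1)}$. Their vertex expanders have $L_2$-mixing time at least $(\log n)^{5/4-o(1)}$ under every reweighting. This left room for small correlation to improve the exponent in the structure theorem, and they asked whether $1/4$ can be replaced by $1/2$.

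\subsection{Our Results}

Our first result improves the random projection bound, with no assumption on triangle inequalities or correlations.

\begin{theorem}\label{thm:sep}
For every $\alpha\in(0,1]$ there are $\beta,c>0$ such that the following holds for all large $n$. Let $x_1,\dots,x_n$ lie in the Euclidean unit ball and satisfy $\Exp_{i,j}\|x_i-x_j\|^2\ge\alpha$. Then there are $A,B\subseteq[n]$ of size at least $\beta n$ with
\[
\|x_i-x_j\|^2\ge c\cdot\frac{\log\log n}{\log n}\qquad\text{for all }i\in A,\ j\in B.
\]
Such sets can be found in randomized polynomial time.
\end{theorem}

This sharpens the Cheeger inequality for vertex expansion.

\begin{corollary}\label{cor:cheeger}
Every connected graph $G$ on sufficiently many vertices satisfies
\[
\lambda^*(G)\gtrsim\psi(G)^2\cdot\frac{\log\log n}{\log n}
\qquad\text{and}\qquad
\tau^*(G)\lesssim\frac1{\psi(G)^2}\cdot\frac{\log^2n}{\log\log n}.
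\]
\end{corollary}

Our main result says that Theorem~\ref{thm:sep} is optimal, however small a polynomial bound we impose on the correlation.

\begin{theorem}[Main]\label{thm:main}
For every $\gamma\in(0,1]$ and infinitely many $n$, there are unit vectors $v_1,\dots,v_n$ and $w_1,\dots,w_n$ with the following properties.
\begin{enumerate}[i)]
\item In each family, every vector is orthogonal to all but at most $n^\gamma$ vectors. In particular, the average correlation is at most $n^{-1+\gamma}$.
\item The squared distances $\|w_i-w_j\|^2$ satisfy the triangle inequality.
\item For every $\beta\in(0,1/2]$ and all $A,B\subseteq[n]$ of size at least $\beta n$, there are $i\in A$ and $j\in B$ with
\[
\|v_i-v_j\|^2\lesssim\frac1{\gamma\beta^2}\cdot\frac{\log\log n}{\log n}
\qquad\text{and}\qquad
\|w_i-w_j\|^2\lesssim\frac1{\sqrt\gamma\,\beta}\cdot\sqrt{\frac{\log\log n}{\log n}}.
\]
\end{enumerate}
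\end{theorem}

So the best separation under the hypothesis of Steurer's conjecture is $\Theta(\log\log n/\log n)$, the same as without that hypothesis. Letting $\gamma$ tend to zero slowly, the vectors $w_i$ have correlation $n^{-1+o(1)}$ and separation $(\log n)^{-1/2+o(1)}$. This gives the exponent asked for in~\cite{EO}. We do not close the remaining factor $\sqrt{\log\log n}$ in the presence of triangle inequalities.

The same construction matches Corollary~\ref{cor:cheeger}, already for mixing in total variation.

\begin{theorem}\label{thm:mix}
For infinitely many $n$ there is a graph $G$ on $n$ vertices with $\psi(G)\ge1/2$ and
\[
\tau^*(G)\gtrsim\frac{\log^2n}{\log\log n}.
\]
\end{theorem}

Thus the worst fastest mixing time of a vertex expander is $\Theta(\log^2n/\log\log n)$. Since $\tau^*\lesssim(\log n)/\lambda^*$, both bounds of Corollary~\ref{cor:cheeger} are tight for constant $\psi(G)$.

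The proof of Theorem~\ref{thm:sep} uses the algorithm and the chaining argument of~\cite{ARV} (see also Lee~\cite{Lee}). Replacing $\log n$ by a local volume ratio is also a known idea~\cite{KLMN,CNR}. What we add is that Euclidean chains force large volume growth at $\Omega(\log\log n)$ different scales, which must share a total budget of $\log n$.

For the examples, we need a space that is locally Euclidean of high dimension, has a very large volume, and has a spectral gap proportional to its dimension. The sphere used in~\cite{KLT} has the first and third properties. Known results on automorphic forms provide all three.

\section{Preliminaries}\label{sec:prelim}

We first fix notation, and then recall what we need about Gaussian processes, reweighted random walks and arithmetic manifolds. Logarithms are natural unless a base is shown. We write $f\lesssim g$ for $f=O(g)$ with an absolute constant. Families of vectors may contain repetitions. Since the families are finite, we may take them in any Hilbert space.

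\subsection{Gaussian Processes}

Let $g$ be a standard Gaussian vector. If $u_1,\dots,u_N$ have norm at most $s$, then
\begin{equation}\label{eq:max}
\Exp\max_i\langle g,u_i\rangle\le s\sqrt{2\log N}.
\end{equation}
If $W$ is an $s$-Lipschitz function of $g$, then each of the events $W\ge\Exp W+u$ and $W\le\Exp W-u$ has probability at most $e^{-u^2/2s^2}$. In particular,
\begin{equation}\label{eq:conc}
\Pp[W\ge a]\ge p\quad\Longrightarrow\quad\Exp W\ge a-s\sqrt{2\log(1/p)}.
\end{equation}

\subsection{Vertex Expansion and Reweighting}

For a graph $G=(V,E)$ on $n$ vertices, let $\partial S$ be the set of vertices outside $S$ with a neighbor in $S$. Define
\[
\psi(G)=\min_{0<|S|\le n/2}\frac{|\partial S|}{|S|}.
\]
We always have $\psi(G)\le2$. A reweighting of $G$ is a symmetric stochastic matrix $P$ with $P(u,v)=0$ whenever $u\ne v$ and $uv\notin E$. Its mixing time is the first $t$ at which every row of $P^t$ is within total variation distance $1/4$ of uniform. Then $\lambda^*(G)$ is the maximum of $1-\lambda_2(P)$, and $\tau^*(G)$ is the minimum mixing time. Passing to the lazy chain gives $\tau^*(G)\lesssim(\log n)/\lambda^*(G)$.

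\begin{fact}[Semidefinite duality, \cite{Roch}]\label{fact:dual}
There are vectors $f(v)$ and numbers $a_v\ge0$, for $v\in V$, such that
\[
\Exp_vf(v)=0,\qquad\Exp_v\|f(v)\|^2=1,\qquad\Exp_va_v^2=\lambda^*(G),
\]
and $\|f(u)-f(v)\|^2\le a_u^2+a_v^2$ for every edge $uv$.
\end{fact}

\subsection{Arithmetic Manifolds}

Let $\HH$ be the hyperbolic plane, with distance $d$. A disc of radius $R$ in $\HH$ has area $2\pi(\cosh R-1)$. We give $\HH^L$ the product Riemannian metric, so $\dist(z,z')^2=\sum_jd(z_j,z_j')^2$. A polydisc of radius $R$ is a product of $L$ open discs of radius $R$.

Let $F$ be a totally real number field of degree $L$ and discriminant $d_F$. Let $\mathcal B$ be a quaternion division algebra over $F$ that splits at every real place, and let $\OO$ be a maximal order in $\mathcal B$. The group $\OO^1$ of elements of reduced norm one is a discrete cocompact subgroup of $\mathrm{SL}_2(\RR)^L$, and so it acts on $\HH^L$. For an integer $m$, put
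\[
\Gamma(m)=\{h\in\OO^1:h-1\in m\OO\}.
\]
We use two classical facts. The first is Shimizu's volume formula; see~\cite[Chapter 39]{Voight}.

\begin{fact}\label{fact:vol}
With the product taken over the primes at which $\mathcal B$ ramifies,
\[
\vol(\OO^1\backslash\HH^L)=2\pi^{-L}\zeta_F(2)\,d_F^{3/2}\prod_{\mathfrak p}(N\mathfrak p-1).
\]
\end{fact}

The second is the analog of Selberg's $3/16$ theorem. It follows from the Jacquet--Langlands correspondence~\cite{JL} and the bound of Gelbart and Jacquet~\cite{GJ}; see the introduction of~\cite{KS}.

\begin{fact}\label{fact:gap}
A nonconstant joint eigenfunction of the $L$ coordinate Laplacians on $\Gamma(m)\backslash\HH^L$ has eigenvalue at least $3/16$ for each of them. Hence the spectral gap of this space is $\lambda_1\ge3L/16$.
\end{fact}

Finally, let $M$ be a compact manifold with normalized volume $\mu$. If a Lipschitz function $\varphi$ is constant on $U$ and on $U'$, and its two values differ by $D$, then the Poincar\'e inequality gives
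\begin{equation}\label{eq:poincare}
\lambda_1\,\mu(U)\mu(U')D^2\le\lambda_1\Var_\mu(\varphi)\le\int|\nabla\varphi|^2\,d\mu .
\end{equation}
The use of this inequality to prove concentration goes back to Gromov and Milman~\cite{GM}.

\section{From Slow Volume Growth to Separated Sets}\label{sec:sep}

In this section we prove Theorem~\ref{thm:sep} and Corollary~\ref{cor:cheeger}. If the algorithm below usually fails, then short pairs can be chained into a ball whose Gaussian width is too large for its volume growth.

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
Set
\[
\sigma=\frac{\sqrt\alpha}4,\qquad\beta_0=\frac\alpha{256},\qquad\delta=\frac{\beta_0^2}4,\qquad r^2=c\cdot\frac{\log\log n}{\log n},
\]
where $c>0$ will be a small constant depending on $\alpha$.

\begin{algo}[Projection and deletion, \cite{ARV}]\label{alg}\mbox{}
\begin{enumerate}
\item Sample $g$. Let $A_g$ and $B_g$ be the $\lceil\beta_0n\rceil$ indices with the smallest and the largest values of $\langle g,x_i\rangle$.
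\item Call $g$ good if $\langle g,x_j-x_i\rangle\ge\sigma$ for all $i\in A_g$ and $j\in B_g$. If $g$ is not good, set $M_g=\emptyset$ and stop.
\item Otherwise, let $M_g$ be a maximal matching of pairs $(i,j)\in A_g\times B_g$ with $\|x_i-x_j\|\le r$. Return the unmatched parts of $A_g$ and $B_g$.
\end{enumerate}
\end{algo}

We call $i$ the tail and $j$ the head of $(i,j)$. We make all choices for $g$ in a fixed half-space and reflect them, so that $M_{-g}$ is $M_g$ with its pairs reversed. The returned sets are $r^2$-separated by maximality.

We first check that $g$ is good with probability at least $8\beta_0$. At least an $\alpha/8$ fraction of the ordered pairs have squared distance at least $\alpha/2$. Each of them has $|\langle g,x_i-x_j\rangle|\ge\sigma$ with probability at least $1/2$. So, with probability at least $\alpha/32=8\beta_0$, at least an $\alpha/32$ fraction of all pairs have this property. If $g$ is not good, every such pair meets $A_g\cup B_g$. For large $n$, less than an $\alpha/32$ fraction of the pairs do so.

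It now suffices to prove that $\Exp|M_g|<\beta_0^2n/2$. Indeed, Markov's inequality then shows that, with probability at least $7\beta_0$, both returned sets have size at least $\beta_0n/2$.

Suppose instead that $\Exp|M_g|\ge\beta_0^2n/2=2\delta n$. Repeatedly delete an index that is matched to a surviving index with probability less than $2\delta$. Each deletion removes less than $2\delta$ pairs in expectation, so a nonempty set $Y$ survives. By the symmetry between $g$ and $-g$,
\begin{equation}\label{eq:core}
\Pp[\,i\text{ is the head of a pair of }M_g\text{ whose tail is in }Y\,]\ge\delta\qquad\text{for all }i\in Y.
\end{equation}

Let $\ell=\lfloor\frac12\log_2(1/r)\rfloor$, so that $\ell\ge\frac14\log\log n$ for large $n$. Put $D=12(\log n)/\ell$. For $T\subseteq Y$, $i\in Y$ and an integer $t\ge0$, define
\[
W_t(i)=\max\{\langle g,x_y-x_i\rangle:y\in T,\ \|x_y-x_i\|\le tr\}.
\]
When the maximum is over a nonempty set, this is a $tr$-Lipschitz function of $g$. Otherwise we set it to $-\infty$. The next claim chooses $T$ and a scale at which $W_t$ is small.

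\begin{claim}\label{claim:upper}
There are an integer $1\le k\le r^{-1/2}$ and a set $T\subseteq Y$ with $|T|\ge|Y|/2$, such that $\Exp W_k(i)\le31\,kr\sqrt D$ for every $i\in Y$.
\end{claim}

\begin{proof}
Let $b_y(s)$ be the number of indices of $Y$ within distance $s$ of $x_y$. For $1\le j\le\ell$, put
\[
E_j(y)=\sum_{q\ge0}2^{-q}\log\frac{b_y(2^{j+2}r)}{b_y(2^{j-q}r)}.
\]
For fixed $q$, the logarithms telescope over $j$ to at most $(q+2)\log n$. Hence $\sum_jE_j(y)\le6\log n$ for every $y$. So, for some $j$, the average of $E_j$ over $Y$ is at most $D/2$. Take $k=2^j$ and $T=\{y\in Y:E_j(y)\le D\}$. Then $|T|\ge|Y|/2$.

Write $s=kr$. Fix $i\in Y$, and let $T_i$ be the set of indices of $T$ within distance $s$ of $x_i$. We may assume that $T_i$ is nonempty. For $y\in T_i$ and $q\ge0$,
\[
b_y(2^{-q}s)\ge e^{-2^qD}\,b_y(4s)\ge e^{-2^qD}\,b_i(2s).
\]
The ball of radius $2^{-q}s$ around $x_y$ lies in the ball of radius $2s$ around $x_i$. Thus a subset of $T_i$ with pairwise distances larger than $2^{1-q}s$ has at most $e^{2^qD}$ elements. A maximal such subset $N_q$ is a $2^{1-q}s$-net of $T_i$.

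We now use Dudley's chaining. Write $x_y-x_i$ as a telescoping sum through the nearest points of $N_0,N_1,\dots$; this sum is finite. The first term has norm at most $s$ and takes at most $e^D$ values. For $q\ge1$, the term from $N_{q-1}$ to $N_q$ has norm at most $6\cdot2^{-q}s$ and takes at most $e^{2^{q+1}D}$ values. By~\eqref{eq:max},
\[
\Exp W_k(i)\le s\sqrt{2D}+\sum_{q\ge1}6\cdot2^{-q}s\sqrt{2^{q+2}D}\le31\,s\sqrt D.\qedhere
\]
\end{proof}

Fix this $k$ and $T$. We next build chains that end in $T$ by adding one matched pair at a time to their beginning.

\begin{claim}\label{claim:lower}
For $0\le t\le k$ there is $S_t\subseteq Y$ with $|S_t|\ge\frac12(\delta/4)^t|Y|$, such that
\[
\Pp[W_t(i)\ge t\sigma/2]\ge1-\delta/2\qquad\text{for all }i\in S_t.
\]
\end{claim}

\begin{proof}
Take $S_0=T$, and suppose that $S_t$ has been found for some $t<k$. Call a pair $(i',i)\in M_g$ useful if $i'\in Y$, $i\in S_t$ and $W_t(i)\ge t\sigma/2$. For a useful pair,
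\[
W_{t+1}(i')\ge t\sigma/2+\sigma.
\]
By~\eqref{eq:core}, each $i\in S_t$ is the head of a useful pair with probability at least $\delta/2$.

Let $\pi(i')$ be the probability that $i'$ is the tail of a useful pair. Since $M_g$ is a matching, $\sum_{i'\in Y}\pi(i')\ge\delta|S_t|/2$. Set
\[
p=\frac{\delta|S_t|}{4|Y|}\ge\frac12\Big(\frac\delta4\Big)^k,\qquad S_{t+1}=\{i'\in Y:\pi(i')\ge p\}.
\]
The indices outside $S_{t+1}$ contribute at most $\delta|S_t|/4$ to the sum, and $\pi\le1$. So $|S_{t+1}|\ge\delta|S_t|/4$.

For $i'\in S_{t+1}$, apply~\eqref{eq:conc} and then the lower tail bound. With probability at least $1-\delta/2$,
\[
W_{t+1}(i')\ge t\sigma/2+\sigma-kr\Big(\sqrt{2\log(1/p)}+\sqrt{2\log(2/\delta)}\Big).
\]
The subtracted term is $O_\alpha(k^{3/2}r)=O_\alpha(r^{1/4})$, which is at most $\sigma/2$ for large $n$.
\end{proof}

The set $S_k$ is nonempty. For $i\in S_k$, \eqref{eq:conc} gives
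\[
\Exp W_k(i)\ge k\sigma/2-kr\sqrt{2\log2}\ge k\sigma/4.
\]
Comparing with Claim~\ref{claim:upper} yields $\sigma/4\le31r\sqrt D\le31\sqrt{48c}$. This is false for small enough $c$, which completes the proof.
\end{proof}

\subsection{The Cheeger Inequality for Vertex Expansion}

\begin{proof}[Proof of Corollary~\ref{cor:cheeger}]
It is enough to bound $\lambda=\lambda^*(G)$. Write $\psi=\psi(G)$, and take $f$ and $a$ from Fact~\ref{fact:dual}. Then $\|f(u)-f(v)\|\le a_u+a_v$ on every edge.

Suppose that $|S|\le n/2$ and that $Z$ contains an endpoint of every edge leaving $S$. Then $\partial(S\setminus Z)\subseteq Z$, so $|Z|\ge\psi(|S|-|Z|)$. Therefore
\begin{equation}\label{eq:cover}
|Z|\ge\psi|S|/3.
\end{equation}
If $\varphi(v)$ is a $1$-Lipschitz function of $f(v)$, then
\[
Z_s=\{v:|\varphi(v)-s|\le a_v\}
\]
contains an endpoint of every edge between $\{\varphi\le s\}$ and $\{\varphi>s\}$. We choose $\varphi$ according to two cases.

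First suppose that, for some $v_0$, at least $n/2$ of the vectors are within distance $1/4$ of $f(v_0)$. Let $\varphi(v)=\max(0,\|f(v)-f(v_0)\|-1/4)$ and $\xi^2=\Exp_v\varphi(v)^2$. We have $\xi\ge3/4$, because $\Exp_v\|f(v)-f(v_0)\|^2\ge1$. By~\eqref{eq:cover},
\[
\frac\psi3\,\xi^2\le\frac1n\int_0^\infty2s|Z_s|\,ds\le\Exp_v4a_v(\varphi(v)+a_v)\le4\sqrt\lambda\,(\xi+\sqrt\lambda).
\]
It follows that $\lambda\gtrsim\psi^2$.

Now suppose that there is no such $v_0$. The set $V_0=\{v:\|f(v)\|\le4\}$ has at least $15n/16$ elements. Each of them is at distance more than $1/4$ from at least $7n/16$ elements of $V_0$.So Theorem~\ref{thm:sep} applies to the vectors $f(v)/4$, $v\in V_0$, with $\alpha=1/600$. It gives sets $A,B$ of size $\Omega(n)$ whose vectors are at distance at least $r\gtrsim\sqrt{\log\log n/\log n}$. Let $\varphi(v)=\dist(f(v),f(A))$. For $0<s<r$, both sides of the cut at level $s$ have size $\Omega(n)$. Applying~\eqref{eq:cover} to the smaller side gives
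\[
r\psi n\lesssim\int_0^r|Z_s|\,ds\le\sum_v2a_v\le2n\sqrt\lambda.
\]
Hence $\lambda\gtrsim\psi^2r^2$.
\end{proof}

\section{Nearly Orthogonal Vectors without Separated Sets}\label{sec:main}

In this section we prove Theorem~\ref{thm:main}. We place a bump function at each point of a net in a manifold of dimension $2L$. The large volume makes most bumps disjoint, while the spectral gap forces large sets to come within distance $O(1/\sqrt L)$ of each other.

\subsection{The Manifold and Its Net}

Fix an integer $K\ge4$. Let $p$ be a prime larger than an absolute constant, and put $L=(p-1)/2$.

\begin{lemma}\label{lem:manifold}
There is a compact manifold $M=\Gamma\backslash\HH^L$ such that
\begin{enumerate}[i)]
\item every polydisc of radius $1$ embeds in $M$;
\item $L^{KL}\le\vol(M)\le L^{5KL}$;
\item $\lambda_1(M)\ge3L/16$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F=\mathbb Q(\cos(2\pi/p))$, which has degree $L$ and discriminant $p^{L-1}$. Let $\mathcal B$ ramify at exactly two places, one above $2$ and one above $3$. Take $m=L^K$ and $\Gamma=\Gamma(m)$. Define $R>1$ by $2\cosh R=m-3$.

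Suppose that $h\in\Gamma$ moves some point by at most $2R$ in every coordinate. An element of $\mathrm{SL}_2(\RR)$ that moves a point by at most $2R$ has trace at most $2\cosh R$ in absolute value. So every conjugate of $\tr h-2$ has absolute value less than $m$. But $\tr h-2$ is $m$ times an algebraic integer, so it is zero. Then $(h-1)^2=0$, and $h=1$ because $\mathcal B$ is a division algebra.

Thus $\Gamma$ acts freely and every polydisc of radius $R$ embeds. This proves (i), and gives
\[
\vol(M)\ge(\pi(m-5))^L\ge m^L.
\]
The index of $\Gamma$ in $\OO^1$ is at most $|\OO/m\OO|=m^{4L}$. Also $\zeta_F(2)\le(\pi^2/6)^L$, and the two ramified primes have norms at most $2^L$ and $3^L$. By Fact~\ref{fact:vol},
\[
\vol(M)\le2(\pi p^{3/2})^Lm^{4L}\le m^{5L}.
\]
Part (iii) is Fact~\ref{fact:gap}.
\end{proof}

Let $r=1/\sqrt L$. Take a maximal subset of $M$ with pairwise distances at least $r$, and partition $M$ into its Voronoi cells. Each cell lies within distance $r$ of its center. It contains the open ball of radius $r/2$ around the center, and hence a polydisc of radius $1/(2L)$. So its volume is at least $(\pi/4L^2)^L$.

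List the center of each cell $C$ exactly $\lceil L^{3L}\vol(C)\rceil$ times. Call the resulting sequence $x_1,\dots,x_n$. If $U$ is a union of cells and $n(U)$ is the number of indices belonging to them, then
\begin{equation}\label{eq:count}
L^{3L}\vol(U)\le n(U)\le1.1\,L^{3L}\vol(U).
\end{equation}
In particular, $KL\log L\le\log n\le6KL\log L$, and so
\begin{equation}\label{eq:L}
\frac1L\le6K\cdot\frac{\log\log n}{\log n}.
\end{equation}

\subsection{The Vectors}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $K=\lceil4/\gamma\rceil$. For $z\in\HH$, let $\phi_z\in L^2(\HH)$ be the unit vector proportional to $\max(0,1-d(z,\cdot))$. Its values are $O(1)$-Lipschitz in $z$, and its support has constant area. Hence, for an absolute constant $C_0$,
\[
1-C_0\,d(z,z')^2\le\langle\phi_z,\phi_{z'}\rangle\le1.
\]
For $z\in\HH^L$, let $\Phi_z=\phi_{z_1}\otimes\dots\otimes\phi_{z_L}$. All the inner products above are nonnegative, so
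\[
\langle\Phi_z,\Phi_{z'}\rangle\ge1-C_0\dist(z,z')^2.
\]

Define $v_i\in L^2(M)$ by summing $\Phi_z$ over all lifts $z$ of $x_i$. By Lemma~\ref{lem:manifold}(i), the summands have disjoint supports, so $v_i$ is a unit vector. For fixed lifts $z$ of $x_i$ and $z'$ of $x_j$, we have $\langle v_i,v_j\rangle=\sum_{h\in\Gamma}\langle\Phi_z,\Phi_{hz'}\rangle$. Keeping only the term of the nearest lift gives
\begin{equation}\label{eq:v}
\|v_i-v_j\|^2\le2C_0\dist(x_i,x_j)^2.
\end{equation}

Let $w_i\in L^2(M\times\RR)$ be the indicator of $\{(y,t):0<t<v_i(y)^2\}$. This is a unit vector, and by Cauchy--Schwarz,
\begin{equation}\label{eq:w}
\|w_i-w_j\|^2=\int_M|v_i^2-v_j^2|\le2\|v_i-v_j\|.
\end{equation}
The equality shows that these squared distances form an $\ell_1$ metric. This proves (ii).

For (i), suppose that $\langle v_i,v_j\rangle$ or $\langle w_i,w_j\rangle$ is nonzero. Then $x_j$ lies in the image of the polydisc of radius $2$ around a fixed lift of $x_i$. So the cell of $x_j$ lies in the image of the polydisc of radius $3$, which has volume at most $57^L$. By~\eqref{eq:count}, the number of such $j$ is at most
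\[
1.1\,L^{3L}\,57^L\le L^{4L}\le n^{4/K}\le n^\gamma.
\]

For (iii), let $U_A$ and $U_B$ be the unions of the cells of the indices in $A$ and in $B$. Both have normalized volume at least $\beta/2$, by~\eqref{eq:count}. Let $D$ be the distance between them. Applying~\eqref{eq:poincare} to $\varphi=\min(D,\dist(\cdot,U_A))$ gives $\lambda_1\beta^2D^2/4\le1$. Hence some $i\in A$ and $j\in B$ satisfy
\[
\dist(x_i,x_j)\le D+2r\le\frac6{\beta\sqrt L}.
\]
Both bounds in (iii) now follow from~\eqref{eq:v}, \eqref{eq:w} and~\eqref{eq:L}. Letting $p$ grow gives infinitely many $n$.
\end{proof}

\section{Slowly Mixing Vertex Expanders}\label{sec:mix}

In this section we prove Theorem~\ref{thm:mix}. We use the points $x_1,\dots,x_n$ of Section~\ref{sec:main} with $K=4$. Let $G$ be the graph on $[n]$ that joins distinct $i,j$ whenever $\dist(x_i,x_j)\le10/\sqrt L$.

\begin{lemma}\label{lem:expansion}
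We have $\psi(G)\ge1/2$.
\end{lemma}

\begin{proof}
Let $0<|S|\le n/2$, and let $U$ be the union of the cells of the indices in $S$. Let $U^+$ be the set of points within distance $D=8/\sqrt L$ of $U$. Applying~\eqref{eq:poincare} to $\varphi=\max(0,D-\dist(\cdot,U))$ gives
\[
\mu(U^+)-\mu(U)\ge\lambda_1D^2\,\mu(U)(1-\mu(U^+))\ge12\,\mu(U)(1-\mu(U^+)).
\]
So either $\mu(U^+)\ge0.9$ or $\mu(U^+)\ge2\mu(U)$.

The center of any cell meeting $U^+$ is within distance $D+2r=10/\sqrt L$ of some $x_i$ with $i\in S$. Thus all the indices of that cell lie in $S\cup\partial S$. In either case, \eqref{eq:count} gives $|S\cup\partial S|\ge1.5|S|$.
\end{proof}

To show that every reweighting is slow, we measure the displacement of the walk in the universal cover. For $z,z'\in\HH^L$, define
\[
\Psi(z,z')=\sum_{j=1}^L\log\cosh d(z_j,z_j').
\]
This function is $\Gamma$-invariant and is at most $\dist(z,z')^2/2$. It is also of negative type~\cite{FH}, meaning that $\sum_{a,b}c_ac_b\Psi(z^a,z^b)\le0$ whenever $\sum_ac_a=0$.

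To verify this, it suffices to take $L=1$. In the hyperboloid model, write $z=z_0(1,u)$ and $z'=z_0'(1,u')$ with $\|u\|,\|u'\|<1$. Then
\[
\log\cosh d(z,z')=\log z_0+\log z_0'-\sum_{q\ge1}\frac{\langle u,u'\rangle^q}q.
\]
The first two terms contribute zero to the quadratic form, and each kernel $\langle u,u'\rangle^q$ is positive semidefinite.

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
Let $P$ be any reweighting of $G$, and let $X_0,X_1,\dots$ be its walk from a uniform start. By Lemma~\ref{lem:manifold}(i), every edge corresponds to a unique geodesic of length less than $1$. Lift the walk along these geodesics to $Z_0,Z_1,\dots\in\HH^L$. The quantity
\[
a(t)=\Exp\Psi(Z_0,Z_t)
\]
does not depend on how the starting point is lifted, and $a(1)\le50/L$.

We claim that $a(2t)\le2a(t)$. This is the usual Markov type argument for Hilbert space~\cite{Ball}. Condition on $X_t$, and fix its lift $Z_t$. By reversibility, $Z_0$ and $Z_{2t}$ are then independent with the same law $\nu$. Apply the negative type inequality to the signed measure $\nu-\delta_{Z_t}$. It gives $\Exp\Psi(Z_0,Z_{2t})\le2\Exp\Psi(Z_t,Z_{2t})$, and averaging over $X_t$ proves the claim.

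Write $V=\vol(M)$, and let $t$ be the largest power of two that is at most $(L\log V)/400$. Then
\[
a(t)\le\frac{50t}L\le\frac{\log V}8.
\]
So there is a starting index, with a lift $z$, from which $\Psi(z,Z_t)\le\frac14\log V$ with probability at least $1/2$.

It remains to count the indices that have a lift $z'$ with $\Psi(z,z')\le\frac14\log V$. The function $\Psi(z,\cdot)$ is $\sqrt L$-Lipschitz, and cells have radius at most $1/\sqrt L$. So the cells of these indices lie in the image of
\[
\Omega=\{z':\Psi(z,z')\le\tfrac14\log V+1\}.
\]
In polar coordinates,
\[
\int_{\HH^L}e^{-2\Psi(z,z')}\,dz'=\Big(2\pi\int_0^\infty\frac{\sinh s}{\cosh^2s}\,ds\Big)^L=(2\pi)^L.
\]
Hence $\vol(\Omega)\le e^2\sqrt V\,(2\pi)^L$. By~\eqref{eq:count} and $V\ge L^{4L}$, these indices form a fraction at most $1.1\,e^2(2\pi)^L/\sqrt V\le1/8$ of $[n]$.

At time $t$, the walk from this start is therefore at total variation distance at least $3/8$ from uniform. This distance is nonincreasing in time, so the mixing time of $P$ exceeds $t$. Finally, $n\le V^2$ and~\eqref{eq:L} give
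\[
t\ge\frac{L\log V}{800}\gtrsim\frac{\log^2n}{\log\log n}.
\]
Together with Lemma~\ref{lem:expansion}, this proves the theorem.
\end{proof}

\section{Conclusions and Open Problems}

Polynomially small correlation does not improve the worst-case separation of Euclidean vectors, and it does not improve the exponent in the structure theorem of~\cite{ARV}. Three questions remain.
\begin{enumerate}
\item Suppose that the vectors satisfy the triangle inequality and have average correlation $n^{-\Omega(1)}$. The best separation lies between $\Omega(1/\sqrt{\log n})$ and $O(\sqrt{\log\log n/\log n})$. Is the larger value always attainable? This would give a route to an $o(\sqrt{\log n})$-approximation for sparsest cut in subexponential time.

\item The squared distances of our vectors $w_i$ form an $\ell_1$ metric. So they obstruct rounding by separated sets, but they are not integrality gaps. Can another rounding method give a constant factor approximation in subexponential time?

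\item Is there a combinatorial construction, without automorphic forms, that attains the bounds of Theorems~\ref{thm:main} and~\ref{thm:mix}?
\end{enumerate}

\end{document}
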